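\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\title{Period Groups and the Integrability of Banach--Lie Algebroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}[definition]{Example}
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}

\newcommand{\RR}{\mathbb R}
\newcommand{\eins}{\mathbf 1}
\newcommand{\bs}{\mathbf s}
\newcommand{\bt}{\mathbf t}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fu}{\mathfrak u}
\newcommand{\calW}{\mathcal W}
\newcommand{\cl}[1]{\langle #1\rangle}
\DeclareMathOperator{\ad}{ad}
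\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\per}{per}

\begin{document}
\maketitle

\begin{abstract}
We attach to each base point of a Banach--Lie algebroid a period group, analogous to the period groups of Banach--Lie algebras and Lie triple systems. We prove that the algebroid belongs to a Banach--Lie groupoid if and only if these groups are uniformly discrete, and that it suffices to check this over a dense set of points. Nothing is assumed about the kernel or the range of the anchor, and the base need not be paracompact. As an application, we characterize the Banach Poisson manifolds that have a symplectic groupoid.
\end{abstract}

\section{Introduction}

A \emph{Banach--Lie algebroid} is a Banach vector bundle $A$ over a Banach manifold $M$ with an anchor map $\rho\colon A\to TM$ and a compatible Lie bracket on its local sections. Every Banach--Lie groupoid has such an algebroid, and $A$ is called \emph{integrable} if it arises in this way.

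The Lie functor for Banach--Lie groupoids is constructed in \cite{BGJP19}. F.~Pelletier and A.~Schmeding study flows and homotopies of Banach--Lie algebroids in \cite{PS26}. The strongest general integration result known to us is that of A.~G.~Shaltut \cite{Sha26}: over a paracompact base, every (first-order) Banach--Lie algebroid belongs to a \emph{local} Banach--Lie groupoid. In this paper, we solve the global problem by giving a necessary and sufficient condition for integrability.

In finite dimensions, non-integrable algebroids were found in \cite{AM85}, and M.~Crainic and R.~L.~Fernandes \cite{CF03} proved that integrability is equivalent to the uniform discreteness of the monodromy groups. Their treatment uses connections, cut-off functions, the leaves of $A$, Lie groups integrating the isotropy algebras $\fg_x=\ker(\rho_x)$, and a foliation of finite codimension on a space of paths. None of these is at our disposal in general. A Banach manifold may have no cut-off functions, $\rho_x$ may have non-closed range and non-complemented kernel, and $\fg_x$ may fail to be integrable.

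If $M$ is a point, the answer is also classical: a Banach--Lie algebra is integrable if and only if its period group, a subgroup of its center, is discrete (cf.\ \cite{EK64} and \cite{GN03}). M.~Klotz \cite{Klo10} carried this over to Lie triple systems. He obtains the period group from path spaces that exist whether or not the triple system is integrable, and he shows that in the integrable case it is the kernel of the exponential map on the center.

The picture for algebroids is similar. The paths in $A$ generate an abstract groupoid $G(A)$, and we define the \emph{period group} $\Pi_x(A)$ as the kernel of an exponential map $\fz(\fg_x)\to G(A)$. Our main result (Theorem~\ref{th:main}) says that \emph{$A$ is integrable if and only if some neighborhood of the zero section contains no non-zero period}. It is enough that the neighborhood has this property over a dense subset of $M$. In that case, $G(A)$ is itself a Banach--Lie groupoid with 1-connected source fibers. As in finite dimensions, manifolds of arrows are not required to be Hausdorff.

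It follows that $A$ is integrable if its isotropy algebras have trivial center on a dense set, or if it admits an injective morphism to an integrable algebroid. For central extensions, we compute the relevant periods as integrals over spheres. Finally, we show that a Banach Poisson manifold has a symplectic groupoid if and only if the period groups of its cotangent algebroid are uniformly discrete. The symplectic form is weak in general and strong for reflexive model spaces.

The proof of the criterion has two steps and does not use the integration theorems quoted above. First, we show that a short geodesic which is trivial in $G(A)$ is a period. The use of a lower bound for periods of orbits and of the adjoint action in this step goes back to \cite{CF03}, and our local Maurer--Cartan form is that of \cite{CMS20}. Secondly, instead of a foliated path manifold, we consider finite strings of geodesics and compare them through germs of their deformations. This step is in the spirit of the holonomy groupoids of \cite{Pra66}, \cite{AB92} and \cite{Deb01}. The only analytic tools in both steps are the implicit function theorem and ordinary differential equations with parameters.

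\tableofcontents

\section{Basic Concepts and Notation}

\subsection{Banach--Lie Algebroids}

All manifolds are smooth and modelled on real Banach spaces. A \emph{submersion} is a map that is a projection in suitable charts. A \emph{domain} is a non-empty open convex subset of a Banach space. The base manifold $M$ is assumed to be Hausdorff.

Let $A\to M$ be a Banach vector bundle. A \emph{frame} is an open set $U\subseteq M$, identified by a chart with an open subset of a Banach space, together with a trivialization $A|_U=U\times E$. We take frames from a fixed atlas. A \emph{Banach--Lie algebroid} structure on $A$ consists of Lie brackets on the spaces of local sections, compatible with restrictions, and a bracket-preserving bundle map $\rho\colon A\to TM$ such that, in each frame,
\begin{equation}\label{eqn:bracket}
[\xi,\eta]\ =\ d\eta(\rho\xi)-d\xi(\rho\eta)+C(\xi,\eta).
\end{equation}
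Here $C$ is a smooth map from $U$ to the Banach space of continuous alternating bilinear maps $E\times E\to E$. Brackets of this form are also called \emph{first-order}. Only these can be integrable (cf.\ \cite[Prop.~2.5]{Sha26}), so that no generality is lost.

We usually suppress the base point and write $d\rho(X)$ and $dC(X)$ for derivatives in the direction $X$. For constant sections $u,v,w\in E$, the axioms read
\begin{gather}
d\rho(\rho u)v-d\rho(\rho v)u\ =\ \rho\,C(u,v),\label{eqn:S1}\\
\sum_{\rm cycl.}\big(dC(\rho u)(v,w)+C(u,C(v,w))\big)\ =\ 0.\label{eqn:S2}
\end{gather}
A \emph{morphism} $\varphi\colon A\to A'$ is a bundle map over a smooth map $\varphi_0\colon M\to M'$ with $\rho'\circ\varphi=T\varphi_0\circ\rho$ that satisfies, in frames,
\begin{equation}\label{eqn:morphism}
d\varphi(\rho u)v-d\varphi(\rho v)u+C'(\varphi u,\varphi v)\ =\ \varphi\,C(u,v).
\end{equation}
By (\ref{eqn:bracket}), every change of frames satisfies (\ref{eqn:morphism}). Hence $C$ induces on $\fg_x:=\ker(\rho_x)$ the structure of a Banach--Lie algebra, called the \emph{isotropy algebra}. Its center is denoted by $\fz(\fg_x)$.

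\subsection{Flat Forms}

Let $\alpha\colon TN\to A$ be a bundle map over a smooth map $f\colon N\to M$. Working in a chart of $N$ and in a frame, we fix vectors $e_i$ of the model space of $N$, write $\partial_i$ for the derivative along $e_i$, and put
$$\alpha_i:=\alpha(e_i),\qquad K_{ij}:=\partial_i\alpha_j-\partial_j\alpha_i+C(\alpha_i,\alpha_j).$$
We call $\alpha$ a \emph{flat form} with \emph{base map} $f$ if $\rho\circ\alpha=Tf$ and all $K_{ij}$ vanish, i.e., $d\alpha(X,Y)+C(\alpha X,\alpha Y)=0$. Pullbacks of flat forms are flat. If $\rho\circ\alpha=Tf$ and $\varphi$ is a morphism, then (\ref{eqn:morphism}) shows that passing to $\varphi\circ\alpha$ replaces $K_{ij}$ by $\varphi K_{ij}$. Thus flatness is independent of the frame and is preserved by morphisms.

\begin{lemma}\label{lem:coframe}
Let $\theta\colon TN\to A$ be a fiberwise invertible bundle map over $f$ with $\rho\circ\theta=Tf$. For a local section $\xi$ of $A$, put $X_\xi:=\theta^{-1}(\xi\circ f)$. Then $\theta$ is flat if and only if $[X_\xi,X_\eta]=X_{[\xi,\eta]}$ for all $\xi,\eta$.
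\end{lemma}
\begin{proof}
By (\ref{eqn:bracket}), we have $d\theta(X_\xi,X_\eta)+C(\xi,\eta)\circ f=[\xi,\eta]\circ f-\theta([X_\xi,X_\eta])$.
\end{proof}

\begin{lemma}\label{lem:variation}
Let $U$ be a frame, $N$ a domain and $J$ an open interval containing $0$. Let $(\gamma,a)\colon N\times J\to U\times E$ be smooth with $\partial_t\gamma=\rho(\gamma)a$, and let $\beta$ be a flat form on $N$ with base map $\gamma(\cdot,0)$. Then there is a unique flat form $a\,dt+b$ on $N\times J$ with base map $\gamma$ whose $N$-component $b$ equals $\beta$ at $t=0$. It is given by the linear equation
\begin{equation}\label{eqn:variation}
\partial_tb_i\ =\ \partial_ia-C(a,b_i),
\end{equation}
so that it depends smoothly on additional parameters.
\end{lemma}
\begin{proof}
Equation (\ref{eqn:variation}) says that $K_{ti}=0$, which proves uniqueness. Let $b$ be its solution with initial value $\beta$. By (\ref{eqn:S1}),
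$$\partial_t(\rho b_i)\ =\ d\rho(\rho a)b_i+\rho\,\partial_ia-\rho\,C(a,b_i)\ =\ d\rho(\rho b_i)a+\rho\,\partial_ia.$$
We also have $\partial_t\partial_i\gamma=d\rho(\partial_i\gamma)a+\rho\,\partial_ia$. Since $\rho b_i$ and $\partial_i\gamma$ agree at $t=0$, they agree everywhere. Thus $\alpha:=a\,dt+b$ satisfies $\rho\circ\alpha=T\gamma$. For any three directions, it follows that
$$\sum_{\rm cycl.}\big(\partial_iK_{jk}+C(\alpha_i,K_{jk})\big)
=\sum_{\rm cycl.}\big(dC(\rho\alpha_i)(\alpha_j,\alpha_k)+C(\alpha_i,C(\alpha_j,\alpha_k))\big),$$
which vanishes by (\ref{eqn:S2}). For directions $j,k$ in $N$, we obtain $\partial_tK_{jk}+C(a,K_{jk})=0$. As $K_{jk}$ vanishes at $t=0$, it vanishes identically.
\end{proof}

\subsection{Banach--Lie Groupoids}

A \emph{Banach--Lie groupoid} over $M$ is a groupoid $H$ with object set $M$ that is a not necessarily Hausdorff manifold, such that the source and target maps $\bs,\bt$ are submersions and all structure maps are smooth (cf.\ \cite{BGJP19}). The product $gh$ is defined if $\bs(g)=\bt(h)$. The source fibers $H_x:=\bs^{-1}(x)$ are always Hausdorff. Indeed, if a net $(g_i)$ in $H_x$ converges to $g$ and $g'$, then $\bt(g)=\bt(g')$, and the constant net $g_i^{-1}g_i=\eins_x$ converges to $g^{-1}g'$. Points of a manifold being closed, we get $g=g'$.

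The algebroid of $H$ is the bundle $\ker(T\bs)$ along the units, with anchor $T\bt$ and with the bracket of right invariant vector fields. We say that $H$ \emph{integrates} $A$ if its algebroid is identified with $A$. Right translation to the units then defines the \emph{Maurer--Cartan form} $\theta^H\colon\ker(T\bs)\to A$. By Lemma~\ref{lem:coframe}, its restriction to each $H_x$ is flat, with base map $\bt$.

\section{Integrability of Banach--Lie Algebroids}

Throughout this section, $A$ is a Banach--Lie algebroid over $M$. We first define the period groups and see why they obstruct integrability. Then we construct an integration when the obstruction vanishes.

\subsection{The Path Groupoid and the Period Groups}

\begin{definition}
The \emph{path groupoid} $G(A)$ is the abstract groupoid over $M$ with the following presentation. For each flat form $\alpha$ on a domain $N$, with base map $f$, and all $p,q\in N$, there is a generator $\alpha_{qp}$ from $f(p)$ to $f(q)$. The relations are
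\begin{equation}\label{eqn:relations}
\alpha_{rq}\,\alpha_{qp}=\alpha_{rp}\qquad\text{and}\qquad(\psi^*\alpha)_{qp}=\alpha_{\psi(q)\psi(p)}
\end{equation}
for all smooth maps $\psi$ between domains.
\end{definition}

An \emph{$A$-path} is a flat form $a\,dt$ on an open interval containing $[0,1]$, i.e., a smooth curve $a$ in $A$ whose base curve $\gamma$ satisfies $\gamma'=\rho a$. We put $[a]:=(a\,dt)_{10}$. Every generator is of this form, as we see by pulling back to a line. In particular, $G(A)$ is a set. A morphism $\varphi\colon A\to A'$ induces a morphism $G(A)\to G(A')$ with $[a]\mapsto[\varphi\circ a]$.

Each $v\in\fg_x$ is a constant $A$-path, whose class we denote by $\exp(v)$. The identity map of $\fz(\fg_x)$, regarded as a 1-form on $\fz(\fg_x)$ with constant base map $x$, is flat. Its generator from $p$ to $q$ is $\exp(q-p)$. Hence $\exp|_{\fz(\fg_x)}$ is a group homomorphism, and every $A$-path $a$ with values in $\fz(\fg_x)$ satisfies
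\begin{equation}\label{eqn:centralPath}
[a]\ =\ \exp\Big(\int_0^1a(t)\,dt\Big).
\end{equation}

\begin{definition}
The \emph{period group} of $A$ at $x$ is
$$\Pi_x(A)\ :=\ \ker(\exp|_{\fz(\fg_x)})\ \leq\ \fz(\fg_x).$$
The period groups are called \emph{uniformly discrete} if there is an open neighborhood $O\subseteq A$ of the zero section with $O\cap\Pi_x(A)=\{0_x\}$ for all $x\in M$. Equivalently, no sequence of non-zero periods converges to a point of the zero section.
\end{definition}

\begin{remark}
The relations (\ref{eqn:relations}) express concatenation and homotopy of $A$-paths. In finite dimensions, $G(A)$ is therefore the Weinstein groupoid of \cite{CF03}, and $\Pi_x(A)$ is the monodromy group $N_x(A)$ considered there. We shall not use this.
\end{remark}

The isotropy algebras need not form a bundle. Nevertheless, $G(A)$ acts on them.

\begin{proposition}\label{prop:Ad}
There is an action of $G(A)$ by linear isomorphisms $\Ad(g)\colon\fg_{\bs(g)}\to\fg_{\bt(g)}$ such that $\Ad(\exp v)=e^{-\ad v}$ for all $v\in\fg_x$.
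\end{proposition}
\begin{proof}
Let $\alpha$ be a flat form on a domain $N$ and $\xi\colon N\to A$ a smooth map over its base map. In a frame, put $\nabla_i\xi:=\partial_i\xi+C(\alpha_i,\xi)$. From (\ref{eqn:S1}), and from (\ref{eqn:S2}) together with $K_{ij}=0$, we obtain
$$\partial_i(\rho\xi)=\rho\nabla_i\xi+d\rho(\rho\xi)\alpha_i,\qquad
\nabla_i\nabla_j\xi-\nabla_j\nabla_i\xi=-dC(\rho\xi)(\alpha_i,\alpha_j).$$
Hence the operators $\nabla_i$ preserve the space of maps with $\rho\xi=0$ and commute on it. By (\ref{eqn:morphism}), their restrictions to this space are independent of the frame. The first formula also shows that a solution of $\nabla_t\xi=0$ along an $A$-path stays in $\ker(\rho)$ if it starts there. Covering the path by finitely many frames, we obtain a well-defined parallel transport between the isotropy algebras at its ends.

Two smooth curves in $N$ from $p$ to $q$ are joined by a linear homotopy, with parameter $\varepsilon$, say. Pull back $\alpha$ by it, and let $\xi(\varepsilon,t)$ be the transport of a fixed isotropy vector along the curve with parameter $\varepsilon$. Then $\nabla_t\nabla_\varepsilon\xi=\nabla_\varepsilon\nabla_t\xi=0$ and $\nabla_\varepsilon\xi=0$ at $t=0$. Therefore $\partial_\varepsilon\xi=\nabla_\varepsilon\xi=0$ at $t=1$. Thus the transport depends only on $\alpha$, $p$ and $q$, and it respects (\ref{eqn:relations}). Along the constant path $v$, the transport equation is $\xi'=-[v,\xi]$.
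\end{proof}

\subsection{Exponential Maps and Short Loops}\label{sec:Exp}

Let $U$ be a frame. For $v\in E$, let $\Fl^v_t$ be the flow of the vector field $\rho(\cdot)v$ on $U$. Let $D_U\subseteq U\times E$ be the open set of all $(x,v)$ for which $\tau(x,v):=\Fl^v_1(x)$ is defined. The $A$-path $t\mapsto(\Fl_t^v(x),v)$ is called the \emph{geodesic} of $(x,v)$ in this frame. Its class defines the \emph{exponential map}
$$\Exp=\Exp_U\colon D_U\to G(A).$$
For $v\in\fg_x$, we have $\Exp(x,v)=\exp(v)$. Affine changes of the parameter show that
\begin{equation}\label{eqn:oneParameter}
\Exp(\Fl^v_t(x),\varepsilon v)\Exp(x,tv)\ =\ \Exp(x,(t+\varepsilon)v).
\end{equation}
In particular, $\Exp(x,v)^{-1}=\Exp(\tau(x,v),-v)$.

For fixed $x$, we apply Lemma~\ref{lem:variation}, locally in $v$, to $\gamma(v,t)=\Fl^v_t(x)$, $a(v,t)=v$ and $\beta=0$. Restriction to $t=1$ gives a flat form $\theta^x$ on $\{v\colon(x,v)\in D_U\}$ with base map $\tau(x,\cdot)$. Explicitly,
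$$\theta^x_v(w)=b(1),\qquad\text{where}\quad b'=w-C(\Fl_t^v(x))(v,b),\quad b(0)=0.$$
The operator $\theta^x_v$ depends smoothly on $(x,v)$, and $\theta^x_0=\id_E$. For $w=v$, the solution is $b(t)=tv$. Hence $\theta^x_{tv}(v)=v$, so that the ray $t\mapsto tv$ pulls $\theta^x$ back to the geodesic of $(x,v)$.

Given $x_0\in U$, we choose an open neighborhood $V=U_0\times B\subseteq D_U$ of $(x_0,0)$ on which $\theta^x_v$ is invertible, where $B$ is a ball around $0$. We call such a set a \emph{normal neighborhood}. For $(x,v)\in V$, the arrow $\Exp(x,v)$ is the generator of $\theta^x|_B$ from $0$ to $v$.

Let $(\gamma,a)$ be an $A$-path in $U\times E$, let $x\in U_0$, and let $c$ be a curve in $B$ with $\theta^x_c(c')=a$ and $\tau(x,c(0))=\gamma(0)$. Then $\tau(x,c)$ and $\gamma$ both solve $y'=\rho(y)a$, so that they coincide. Thus $c$ pulls $\theta^x$ back to the given path, and
\begin{equation}\label{eqn:develop}
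\Exp(x,c(1))\ =\ [a]\,\Exp(x,c(0)).
\end{equation}
In particular, let $m(x,u,w):=c(1)$, where $\theta^x_c(c')=w$ and $c(0)=u$. This defines a smooth map on an open neighborhood of $V\times\{0\}$ in $V\times E$ with
\begin{gather}
\Exp(x,m(x,u,w))\ =\ \Exp(\tau(x,u),w)\Exp(x,u),\label{eqn:m}\\
m(x,u,0)=u,\qquad\partial_wm(x,u,0)=(\theta^x_u)^{-1}.\label{eqn:dm}
\end{gather}

\begin{proposition}\label{prop:shortLoops}
For each $x_0\in U$, there is a neighborhood $V_1$ of $(x_0,0)$ in $D_U$ such that every $(y,w)\in V_1$ with $\Exp(y,w)=\eins_y$ lies in $\Pi_y(A)$.
\end{proposition}
\begin{proof}
Choose a neighborhood $U_1$ of $x_0$ on which $\|d\rho\|$ and $\|C\|$ are bounded by some $L$. Choose $V_1$ such that, for all $(y,w)\in V_1$, we have $L\|w\|<1$ and the curve $\gamma(t)=\Fl_t^w(y)$, $t\in[0,1]$, stays in $U_1$.

Assume that $\Exp(y,w)=\eins_y$. Then $\gamma$ is closed, and we use the usual estimate for periodic orbits (cf.\ \cite{Yor69}). Put $k:=\max\|\gamma'\|$. We have $\gamma''=d\rho(\gamma')w$ and
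$$\gamma'(t)\ =\ \int_0^1\big(\gamma'(t)-\gamma'(r)\big)\,dr,$$
so that $k\leq L\|w\|k$. Hence $k=0$, i.e., $w\in\fg_y$ and $\exp(w)=\eins_y$.

By Proposition~\ref{prop:Ad}, the operator $T:=-\ad w$ on $\fg_y$ satisfies
$$0\ =\ e^T-\id\ =\ T\sum_{n\geq0}\frac{T^n}{(n+1)!}.$$
Since $\|T\|<1$, the sum has distance at most $e-2<1$ from the identity and is invertible. Thus $T=0$, i.e., $w$ is central.
\end{proof}

\subsection{The Period Groups of an Integrable Algebroid}

Let $H$ be a Banach--Lie groupoid integrating $A$. A \emph{primitive} of a flat form $\alpha$ on $N$ is a smooth map $h$ from $N$ to a source fiber with $h^*\theta^H=\alpha$. Let $\widetilde H$ be the set of homotopy classes, with fixed ends, of paths in source fibers that start at units. Right translation and concatenation make it an abstract groupoid.

\begin{proposition}\label{prop:dev}
Every flat form on a domain has a primitive $h$, which is unique up to a right translation. There is an isomorphism $G(A)\to\widetilde H$ whose composition with the endpoint map is
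$$\dev\colon G(A)\to H,\quad\alpha_{qp}\mapsto h(q)h(p)^{-1}.$$
In particular, $\dev$ is bijective if and only if all source fibers of $H$ are 1-connected.
\end{proposition}
\begin{proof}
Let $\alpha$ be flat on a domain $N$, with base map $f$. We construct a primitive near a given point, which we take to be $0$. Choose a frame around $f(0)$, and let $X_w$ be the right invariant vector field of the constant section $w\in E$. For $n$ near $0$, the problem
$$\partial_tc(n,t)=X_{\alpha_{tn}(n)}(c(n,t)),\qquad c(n,0)=\eins_{f(0)},$$
where $\alpha_{tn}$ is the value of $\alpha$ at the point $tn$, has a solution for $-1<t<2$. Both $\bt(c(n,t))$ and $f(tn)$ solve $y'=\rho(y)\alpha_{tn}(n)$, so that they agree. The flat form $c^*\theta^H$ and the pullback of $\alpha$ by $(n,t)\mapsto tn$ thus have the same base map and the same $dt$-component. Their other components vanish at $t=0$. By Lemma~\ref{lem:variation}, the two forms coincide, so that $c(\cdot,1)$ is a local primitive.

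Right translates of primitives are primitives. Two primitives on a connected open set that agree at one point are equal, since they solve the same differential equation along each curve. Hence the germs of primitives with values in $H_{f(0)}$ form a covering space of $N$. As $N$ is 1-connected, there is a global primitive.

We send $\alpha_{qp}$ to the class of $(h\circ\ell)\,h(p)^{-1}$, where $\ell$ is any path in $N$ from $p$ to $q$. This respects (\ref{eqn:relations}) and defines a morphism $G(A)\to\widetilde H$. It is surjective, because the inclusion of a convex chart of $H_x$ is a primitive of $\theta^H$.

Conversely, cut a path in $H_x$ into pieces lying in convex charts, and multiply the generators of $\theta^H$ that belong to the ends of the pieces. By (\ref{eqn:relations}), the product does not depend on the charts or on the subdivision. Subdividing a square shows that it depends only on the homotopy class. Since $\theta^H$ is right invariant, we obtain a morphism $\widetilde H\to G(A)$. It is a left inverse of the first one, since $h^*\theta^H=\alpha$.
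\end{proof}

For $v\in\fg_x$, the arrow $\exp_H(v):=\dev(\exp v)$ is the value at $1$ of the one-parameter group generated by $v$. We obtain the formula that is familiar for Lie algebras and triple systems (cf.\ \cite[Prop.~III.8]{GN03} and \cite{Klo10}).

\begin{corollary}\label{cor:kernel}
If $H$ has 1-connected source fibers, then $\Pi_x(A)=\ker(\exp_H|_{\fz(\fg_x)})$.
\end{corollary}

\begin{corollary}\label{cor:necessary}
If $A$ is integrable, then the zero section has an open neighborhood $O$ such that every $v\in O\cap\fg_x$ with $\exp(v)=\eins_x$ is zero.
\end{corollary}
\begin{proof}
In a frame, $\dev(\Exp(x,v))$ is the time-1-flow of $X_v$ applied to $\eins_x$. This map is smooth near $(x_0,0)$. Its differential there is the isomorphism $T_{x_0}M\oplus A_{x_0}\to T_{\eins_{x_0}}H$ given by the unit section and the inclusion. Hence $\Exp$ is injective on some normal neighborhood of $(x_0,0)$. Let $O$ be the union of these neighborhoods.
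\end{proof}

\subsection{The Groupoid of Strings}

In this subsection, $A$ is arbitrary again. We construct a groupoid $\widehat G(A)$ in which every relation persists under deformation. This will give us smooth changes of charts.

\begin{definition}
Let $(S,o)$ be a pointed manifold. A germ $P\colon(S,o)\to G(A)$ is called \emph{small} if $P=\Exp_U\circ\,\sigma$ for a frame $U$ and a smooth germ $\sigma\colon(S,o)\to D_U$ with $\sigma(o)$ in the zero section.
\end{definition}

The composition of a small germ with a smooth germ of pointed manifolds is small.

\begin{lemma}\label{lem:small}
We have:
\begin{enumerate}
\item[\rm(1)] Let $a(r,\cdot)$, $r\in S$, be a smooth family of $A$-paths with $a(o,\cdot)=0_x$. Then the germ $r\mapsto[a(r,\cdot)]$ is small, and any frame around $x$ can be used to represent it. In particular, a small germ with value $\eins_x$ can be represented in any frame around $x$.
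\item[\rm(2)] Pointwise inverses and pointwise products of composable small germs are small.
\item[\rm(3)] Let $\sigma,\sigma'\colon(S,o)\to D_U$ be smooth germs with $\sigma(o)=\sigma'(o)$, and let $P$ be a small germ for which $\Exp(\sigma')\,P\,\Exp(\sigma)^{-1}$ is defined. Then this product is small.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Choose a frame around $x$ and a normal neighborhood of $(x,0)$. For $r$ near $o$, the path $a(r,\cdot)$ lies in this frame for $t$ near $[0,1]$. Let $x(r)$ be the initial point of its base curve, and solve
$$\theta^{x(r)}_c(c')=a(r,t),\qquad c(0)=0.$$
For $r=o$, the solution is zero. Hence, for $r$ near $o$, there is a solution $c_r$ around $[0,1]$ that depends smoothly on $r$. By (\ref{eqn:develop}), we have $[a(r,\cdot)]=\Exp(x(r),c_r(1))$. The last assertion follows by applying this to the geodesics of another frame.

(2) This follows from (\ref{eqn:oneParameter}) and (\ref{eqn:m}) after passing to a common frame.

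(3) Write $\sigma=(x,v)$, $\sigma'=(x',v')$ and $P=\Exp_U(x,w)$, where all entries depend on $r$ and $w(o)=0$. Then $x'=\tau(x,w)$. Put
$$a(\varepsilon,t):=v+\varepsilon(v'-v),\qquad\gamma(\varepsilon,t):=\Fl_t^{v+\varepsilon(v'-v)}\big(\Fl^w_\varepsilon(x)\big).$$
For $r$ near $o$, these maps are defined on a fixed open square containing $[0,1]^2$. Lemma~\ref{lem:variation} with $\beta=w\,d\varepsilon$ yields a flat form $a\,dt+b\,d\varepsilon$ that depends smoothly on $r$. For $r=o$, we have $b=0$ by (\ref{eqn:variation}). Going around the unit square, we obtain
$$\Exp(\sigma')\,P\ =\ [b(\cdot,1)]\,\Exp(\sigma),$$
so that the assertion follows from (1).
\end{proof}

A \emph{string} is a finite sequence $\omega=\xi_n\cdots\xi_1$ of elements $\xi_i=(x_i,v_i)\in D_{U_i}$ with $x_{i+1}=\tau(\xi_i)$, the frames $U_i$ being part of the data. Its source is $x_1$ and its target is $\tau(\xi_n)$. We also admit an empty string at each point of $M$. For fixed frames, the coordinates $(x_1,v_1,\ldots,v_n)$ identify the strings with an open subset of $U_1\times E_1\times\cdots\times E_n$. Thus all strings form a manifold $\calW$. For $z$ near the source of $\omega$, let $\omega[z]$ be the string with source $z$ that has the same frames and the same $v_i$ as $\omega$.

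The \emph{reverse} $\bar\omega$ is obtained by reversing the order and replacing each $(x,v)$ by $(\tau(x,v),-v)$. Reversal, concatenation and the passage to a substring are smooth operations. We put
$$\Exp\colon\calW\to G(A),\quad\xi_n\cdots\xi_1\mapsto\Exp(\xi_n)\cdots\Exp(\xi_1).$$
This map is surjective. Indeed, for a flat form $\alpha$, the germ of $(q,p)\mapsto\alpha_{qp}$ at each point of the diagonal is small by Lemma~\ref{lem:small}(1), and we can subdivide any line segment.

\begin{definition}
A string $\nu$ is called \emph{null} if the germ of $\Exp\colon\calW\to G(A)$ at $\nu$ is small. For strings with the same source, we write $\omega\approx\omega'$ if $\omega'\bar\omega$ is null.
\end{definition}

\begin{proposition}
The relation $\approx$ is an equivalence relation compatible with concatenation. The quotient $\widehat G(A):=\calW/{\approx}$ is a groupoid over $M$, and $\Exp$ induces a surjective morphism $\widehat G(A)\to G(A)$.
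\end{proposition}
\begin{proof}
Empty strings are null. Whenever the strings below are defined, we have three rules:
\begin{enumerate}
\item[(i)] Reverses and concatenations of null strings are null.
\item[(ii)] If $\nu$ is null, then so is $\omega\nu\bar\omega$.
\item[(iii)] If $\omega_2\bar\chi\chi\omega_1$ is null, then so is $\omega_2\omega_1$.
\end{enumerate}
Rule (i) is Lemma~\ref{lem:small}(2), and (ii) follows from Lemma~\ref{lem:small}(3) by induction on the length of $\omega$. For (iii), we send a string $\omega_2'\omega_1'$ near $\omega_2\omega_1$ to $\omega_2'\,\overline{\chi[z]}\,\chi[z]\,\omega_1'$, where $z$ is the target of $\omega_1'$. This map is smooth and does not change the value of $\Exp$.

Reflexivity follows from (ii), symmetry from (i), and transitivity from (i) and (iii). Let $\omega\approx\omega'$. Then $\Exp(\omega)=\Exp(\omega')$, so that the targets agree. By (ii), we have $\chi\omega\approx\chi\omega'$. Further, $(\omega'\bar\omega)(\omega\chi\bar\chi\bar\omega)$ is null by (i) and (ii), so that $\omega\chi\approx\omega'\chi$ by (iii). Finally, $\bar\omega\omega$ and $\omega\bar\omega$ are equivalent to empty strings by (ii).
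\end{proof}

We write $\cl\omega$ for the class of $\omega$, and $\cl{x,v}$ for the class of $(x,v)\in D_U$.

\begin{lemma}\label{lem:transfer}
Let $P,P'\colon S\to\calW$ be smooth maps with $\Exp\circ P=\Exp\circ P'$. If $\bs\circ P$ is a submersion, then $\cl{P(r)}=\cl{P'(r)}$ for all $r\in S$.
\end{lemma}
\begin{proof}
Choose a local section $j$ of $\bs\circ P$ through $r$. A string near $P'(r)\overline{P(r)}$ has the form $\omega'\bar\omega$, where $\omega'$ and $\omega$ have a common source $z$. We have
$$\Exp(\omega'\bar\omega)\ =\ \Exp\big(\omega'\,\overline{P'(j(z))}\big)\,\Exp\big(P(j(z))\,\bar\omega\big).$$
Both factors are small germs, since $P'(r)\overline{P'(r)}$ and $P(r)\overline{P(r)}$ are null. Hence their product is small.
\end{proof}

In particular, $\cl{x,0}$ is a unit, and (\ref{eqn:oneParameter}) and (\ref{eqn:m}) remain valid in $\widehat G(A)$, with $\cl{\cdot}$ in place of $\Exp$. Indeed, the source $x$ is a free variable in these identities.

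\subsection{Integrability Criterion for Banach--Lie Algebroids}

\begin{lemma}\label{lem:injective}
Assume that the zero section has an open neighborhood $O$ with $O\cap\Pi_y(A)=\{0_y\}$ for all $y$ in a dense subset $M_0\subseteq M$. Then, for each frame $U$ and each $x_0\in U$, the map $(x,v)\mapsto\cl{x,v}$ is injective on some normal neighborhood of $(x_0,0)$.
\end{lemma}
\begin{proof}
By (\ref{eqn:dm}) and the implicit function theorem, there is a smooth map $\delta$ near $(x_0,0,0)$ with $\delta(x_0,0,0)=0$ and $m(x,v,\delta(x,u,v))=u$. By (\ref{eqn:m}),
\begin{equation}\label{eqn:delta}
\Exp(x,u)\Exp(x,v)^{-1}\ =\ \Exp\big(\tau(x,v),\delta(x,u,v)\big),
\end{equation}
and $\delta(x,u,v)=0$ implies $u=v$. Let $V_1$ be as in Proposition~\ref{prop:shortLoops}. We choose a normal neighborhood $U'\times B'$ so small that $(\tau(x,v),\delta(x,u,v))$ is defined and lies in $O\cap V_1$ for all $x\in U'$ and $u,v\in B'$.

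Suppose that $\cl{x,u}=\cl{x,v}$ for such $x,u,v$. Then the germ at $x$ of $z\mapsto\Exp(z,v)\Exp(z,u)^{-1}$ is small. It can therefore be written as $\Exp_U(\tau(z,u),w(z))$ with a smooth $w$ and $w(x)=0$. Putting $\tilde u(z):=m(z,u,w(z))$, we obtain
$$\tilde u(x)=u\qquad\text{and}\qquad\Exp(z,\tilde u(z))=\Exp(z,v)\quad\text{for all $z$ near $x$.}$$
By (\ref{eqn:delta}) and Proposition~\ref{prop:shortLoops}, the vector $\delta(z,\tilde u(z),v)$ is a period at $\tau(z,v)$ that lies in $O$. Hence $\tilde u(z)=v$ whenever $\tau(z,v)\in M_0$. Since $\tau(\cdot,v)=\Fl_1^v$ is a local diffeomorphism, these $z$ are dense near $x$. By continuity, $u=v$.
\end{proof}

\begin{proposition}\label{prop:smooth}
Under the assumption of Lemma~\ref{lem:injective}, $\widehat G(A)$ is a Banach--Lie groupoid integrating $A$, and $\dev(\Exp(\omega))=\cl\omega$ for every string $\omega$.
\end{proposition}
\begin{proof}
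\emph{Charts.} Let $\omega$ be a string, and let $y(z)$ be the target of $\omega[z]$. Choose a frame $U$ around the target of $\omega$ and a normal neighborhood $V$ of the zero vector at this point as in Lemma~\ref{lem:injective}. On the open set of all $(z,v)$ for which $\omega[z]$ is defined and $(y(z),v)\in V$, we put
$$\phi(z,v):=(y(z),v)\,\omega[z]\ \in\calW,\qquad\Phi(z,v):=\cl{\phi(z,v)}.$$
The maps $\Phi$ are injective by the choice of $V$, and their images cover $\widehat G(A)$.

Let $P\colon S\to\calW$ be smooth with $\cl{P(o)}=\Phi(z_1,v_1)$. We claim that, near $o$, the map $\cl{P}$ is the composition of $\Phi$ with a smooth map. Put $z(r):=\bs(P(r))$ and
$$Q(r)\ :=\ P(r)\,\overline{\phi(z(r),v_1)}.$$
Then $Q(o)$ is a null string at the point $\tau(y(z_1),v_1)\in U$. Hence $\Exp=\Exp_U\circ\,\sigma$ on an open neighborhood of $Q(o)$ in $\calW$, where $\sigma$ is smooth and $\sigma(Q(o))$ is a zero vector. By Lemma~\ref{lem:transfer}, we have $\cl\nu=\cl{\sigma(\nu)}$ on this neighborhood. Thus
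$$\cl{Q(r)}\ =\ \cl{\tau(y(z(r)),v_1),\,w(r)}$$
with a smooth $w$ and $w(o)=0$. Now (\ref{eqn:m}), read in $\widehat G(A)$, gives
$$\cl{P(r)}\ =\ \Phi\big(z(r),\,m(y(z(r)),v_1,w(r))\big),$$
which proves the claim.

Applying the claim to the maps $\phi$ themselves, we see that the transitions between the maps $\Phi$ have open domains and are smooth. Thus $\widehat G(A)$ becomes a manifold. By the claim, a map into it is smooth if and only if it locally lifts to a smooth map into $\calW$. It follows that the unit map, the inversion and the target map are smooth. The source map is the projection $(z,v)\mapsto z$ in each chart, so that $\bs$ and $\bt$ are submersions. The multiplication is smooth, because we can lift both factors locally and concatenate the lifts.

\emph{The algebroid.} For empty $\omega$, the chart is $(x,v)\mapsto\cl{x,v}$. Hence
$$\iota(\xi)\ :=\ \frac{d}{d\varepsilon}\Big|_{\varepsilon=0}\cl{\varepsilon\xi}$$
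defines a bundle isomorphism from $A|_U$ onto $\ker(T\bs)$ along the units over $U$. It is independent of the frame. Indeed, for a second frame $U'$, the proof of Lemma~\ref{lem:small}(1) gives a smooth $\sigma$ with $\Exp_{U'}=\Exp_U\circ\,\sigma$ near $0_x$. This identity passes to $\widehat G(A)$ by Lemma~\ref{lem:transfer}. By construction, $\sigma(\varepsilon\xi)=(x,c(\varepsilon))$, where $c(0)=0$ and $\theta^x_c(c')$ is the $U'$-geodesic of $\xi\in A_x$. Thus $c'(0)=\xi$, as required.

In the chart $V$, the target map is $\tau$. By (\ref{eqn:m}) and (\ref{eqn:dm}), the right invariant vector field of $\iota\circ\xi$, for a local section $\xi$ over $U$, is
$$(x,u)\ \mapsto\ (\theta^x_u)^{-1}\xi(\tau(x,u)).$$
Since $\theta^x$ is flat with base map $\tau(x,\cdot)$, Lemma~\ref{lem:coframe} shows that $\iota$ preserves anchors and brackets.

Finally, (\ref{eqn:oneParameter}) in $\widehat G(A)$ shows that $t\mapsto\cl{x,tv}$ is a primitive of the geodesic of $(x,v)\in D_U$. Hence $\dev(\Exp(x,v))=\cl{x,v}$, and the last assertion follows by taking products.
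\end{proof}

\begin{theorem}[Integrability Criterion for Banach--Lie algebroids]\label{th:main}
For a Banach--Lie algebroid $A$ over $M$, the following are equivalent:
\begin{enumerate}
\item[\rm(a)] $A$ is integrable to a Banach--Lie groupoid.
\item[\rm(b)] The path groupoid $G(A)$ can be made a Banach--Lie groupoid with 1-connected source fibers that integrates $A$.
\item[\rm(c)] The period groups $\Pi_x(A)$ are uniformly discrete.
\item[\rm(d)] The zero section has an open neighborhood $O$ with $O\cap\Pi_x(A)=\{0_x\}$ for all $x$ in a dense subset of $M$.
\end{enumerate}
\end{theorem}
\begin{proof}
The implications (b)$\Rightarrow$(a) and (c)$\Rightarrow$(d) are trivial, and (a)$\Rightarrow$(c) follows from Corollary~\ref{cor:necessary}. Assume (d). By Proposition~\ref{prop:smooth}, the groupoid $\widehat G(A)$ integrates $A$, and the surjective morphism $\widehat G(A)\to G(A)$ has the left inverse $\dev$. Hence both maps are bijective. By Proposition~\ref{prop:dev}, the source fibers of $\widehat G(A)\cong G(A)$ are 1-connected.
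\end{proof}

\subsection{Constructing Integrable and Non-Integrable Algebroids}

\begin{proposition}\label{prop:pullback}
Let $\varphi\colon A\to A'$ be a morphism to an integrable Banach--Lie algebroid. If $\varphi$ is injective on $\fz(\fg_x)$ for all $x$ in a dense subset of $M$, then $A$ is integrable.
\end{proposition}
\begin{proof}
Choose $O'\subseteq A'$ as in Corollary~\ref{cor:necessary} and put $O:=\varphi^{-1}(O')$. For $v\in O\cap\Pi_x(A)$, the arrow $\exp(\varphi v)$ is the image of $\exp(v)$ and hence a unit. Thus $\varphi v=0$, and Condition (d) of Theorem~\ref{th:main} holds.
\end{proof}

\begin{corollary}
A Banach--Lie algebroid $A$ is integrable in each of the following cases:
\begin{enumerate}
\item[\rm(1)] The isotropy algebras have trivial center on a dense subset of $M$. This holds in particular if the anchor is injective on a dense subset.
\item[\rm(2)] $A$ admits a fiberwise injective morphism to an integrable algebroid.
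\item[\rm(3)] $A=M\times\fg$ is the algebroid of a smooth infinitesimal action of an integrable Banach--Lie algebra $\fg$.
\end{enumerate}
\end{corollary}
\begin{proof}
Apply Proposition~\ref{prop:pullback} to the anchor $A\to TM$, to the given morphism, and to the projection $M\times\fg\to\fg$, respectively. Note that the pair groupoid $M\times M$ integrates $TM$.
\end{proof}

The images in (1) and (2) need not be closed, and the action in (3) need not be complete. For the finite-dimensional counterparts, cf.\ \cite{Deb01}, \cite{CF03}, \cite{MM02} and \cite{Daz97}. In finite dimensions, every smooth family of Lie algebras is integrable as well (cf.\ \cite{DL66}). The criterion explains why this fails for Banach--Lie algebras, even if each member of the family is integrable.

\begin{example}
Let $\fu$ be the Lie algebra of the unitary group of an infinite-dimensional separable complex Hilbert space. This group is contractible (cf.\ \cite{Kui65}), so that $2\pi i$ is a period of $\fu$ by Corollary~\ref{cor:kernel}. Choose a continuous linear projection $p$ onto the center $\RR i$, and put
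$$T_t:=\id-p+tp,\qquad[u,v]_t:=T_t[u,v]\qquad(t\in\RR).$$
For $t\neq0$, the map $T_t$ is an isomorphism from $\fu$ onto $(\fu,[\cdot,\cdot]_t)$. For $t=0$, we obtain the Lie algebra $(\fu/\RR i)\times\RR$. All these Lie algebras are integrable. They form a Banach--Lie algebroid $A=\RR\times\fu$ with zero anchor. Regarding $T_t$ as a morphism $\fu\to A$, we see that $2\pi it\in\Pi_t(A)$. Hence $A$ is not integrable over any neighborhood of $0$.
\end{example}

We now compute the periods of central extensions, following the pattern of \cite{Nee02} for groups and of \cite{Cra04} for finite-dimensional algebroids. Let $H$ be a Banach--Lie groupoid with 1-connected source fibers and algebroid $A'$, and let $\fz$ be a Banach space. Let $\kappa$ be a $\fz$-valued 2-cocycle on $A'$. This means that $\kappa$ is a smooth alternating bilinear form for which $A:=A'\times\fz$, with the anchor of $A'$ and with
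$$C\big((u,\zeta),(v,\zeta')\big):=\big(C'(u,v),\kappa(u,v)\big),$$
is a Banach--Lie algebroid. By (\ref{eqn:S2}), the right invariant 2-form $\kappa_x:=\kappa(\theta^H\cdot,\theta^H\cdot)$ on $H_x$ is closed. Integration over smooth spheres defines the \emph{period morphism} $\per_x\colon\pi_2(H_x)\to\fz$.

\begin{proposition}
We have $\Pi_x(A)\cap\fz=\im(\per_x)$. The algebroid $A$ is integrable if and only if the groups $\im(\per_x)$ are uniformly discrete in the bundle $M\times\fz$.
\end{proposition}
\begin{proof}
A flat form of $A$ on a domain is a pair $(\beta,\lambda)$, where $\beta$ is a flat form of $A'$, with a primitive $h$ in some $H_x$, and $\lambda$ is a $\fz$-valued 1-form with $d\lambda=-h^*\kappa_x$.

Represent an element of $\pi_2(H_x)$ by a smooth map $h\colon\RR^2\to H_x$ that equals $\eins_x$ outside a compact subset of $(0,1)^2$. Choose $\lambda$ with $d\lambda=-h^*\kappa_x$. Going around the unit square and using (\ref{eqn:centralPath}), we get $\exp(\oint\lambda)=\eins_x$. Since $\oint\lambda=-\int h^*\kappa_x$, this proves $\im(\per_x)\subseteq\Pi_x(A)$.

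For the converse, consider pairs $(c,\zeta)$, where $\zeta\in\fz$ and $c$ is a smooth singular 1-chain in some $H_x$ with $\partial c=g-\eins_x$ for some $g\in H_x$. Identify two pairs if they differ by $(\partial\Sigma,-\int_\Sigma\kappa_x)$ for a smooth 2-chain $\Sigma$. All chains have integer coefficients. The classes form a groupoid with product $(c',\zeta')(c,\zeta)=(c'g+c,\zeta'+\zeta)$. By Stokes' Theorem, the assignment
$$(\beta,\lambda)_{qp}\ \mapsto\ \Big((h\circ\ell)\,h(p)^{-1},\ \int_\ell\lambda\Big)$$
does not depend on the smooth path $\ell$ from $p$ to $q$. Hence it defines a morphism on $G(A)$, which sends $\exp(\zeta)$ to the class of $(0,\zeta)$. Every $\zeta\in\Pi_x(A)\cap\fz$ is therefore the integral of $\kappa_x$ over a 2-cycle. As $H_x$ is 1-connected, the Hurewicz Theorem gives $\zeta\in\im(\per_x)$.

By Corollary~\ref{cor:necessary}, applied to $A'$, all periods of $A$ in a suitable neighborhood of the zero section lie in $M\times\fz$. The last assertion now follows from Theorem~\ref{th:main}.
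\end{proof}

\subsection{Integrability of Banach Poisson Manifolds}

A \emph{Banach Poisson manifold} (cf.\ \cite{OR03}) is a manifold $M$ with a skew-symmetric bundle map $\sharp\colon T^*M\to TM$ such that $\{f,g\}:=dg(\sharp df)$ satisfies the Jacobi identity on local functions. Put $\pi(\xi,\eta):=\eta(\sharp\xi)$. The anchor $\sharp$ and the Koszul bracket
$$[\xi,\eta]:=\mathcal L_{\sharp\xi}\eta-\mathcal L_{\sharp\eta}\xi-d(\pi(\xi,\eta))$$
make $T^*M$ a Banach--Lie algebroid. In the frame given by a chart, we have $C(\xi,\eta)(X)=d\pi(X)(\xi,\eta)$.

A \emph{symplectic groupoid} of $M$ is a Banach--Lie groupoid $H$ integrating $T^*M$, together with a closed and weakly non-degenerate 2-form $\Omega$ with the following two properties. It is \emph{multiplicative}, i.e., $(gk)^*\Omega=g^*\Omega+k^*\Omega$ for all composable smooth maps $g,k$ into $H$. Further,
\begin{equation}\label{eqn:moment}
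\Omega(X,Y)\ =\ \theta^H(X)\big(T\bt(Y)\big)\qquad\text{for $X\in\ker(T\bs)$ and all $Y$.}
\end{equation}
The latter condition says that the right invariant vector field of $df$ is the Hamiltonian vector field of $f\circ\bt$, so that $\bt$ is a Poisson map. The following theorem extends the finite-dimensional results of \cite{MX00} and \cite{CF04}. The formula for $\Omega$ is the one of \cite{CaF01}.

\begin{theorem}
A Banach Poisson manifold $M$ has a symplectic groupoid if and only if the period groups of $T^*M$ are uniformly discrete. If $M$ is modelled on reflexive spaces, then $\Omega$ is strongly non-degenerate.
\end{theorem}
\begin{proof}
By Theorem~\ref{th:main}, the condition is necessary, and it provides an integration $H$ with 1-connected source fibers. It remains to construct $\Omega$.

By a \emph{family}, we mean a continuous map $c\colon S\times[0,1]\to H$, smooth on the pieces given by a subdivision of $[0,1]$, such that $\bs\circ c$ is independent of $t$. With $a:=\theta^H(\partial_tc)$ and $\gamma:=\bt\circ c$, we define forms on $S$ by
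$$\Lambda^c:=\int_0^1a(d_S\gamma)\,dt,\qquad\Omega^c:=d\Lambda^c.$$
They are additive under concatenation, change sign under reversal, and are compatible with pullbacks in $S$. We claim that the germ of $\Omega^c$ at $o\in S$ depends only on the germs of the ends $c_0$ and $c_1$.

First, let $c$ depend on a further parameter $\varepsilon$, of which $\bs\circ c$ is independent, and put $b:=\theta^H(\partial_\varepsilon c)$. Flatness gives $\partial_t\gamma=\sharp a$, $\partial_\varepsilon\gamma=\sharp b$ and $\partial_\varepsilon a-\partial_tb=C(a,b)$. In a chart, we obtain
\begin{align*}
\partial_\varepsilon\big(a(d_S\gamma)\big)-\partial_t\big(b(d_S\gamma)\big)
&=d\pi(d_S\gamma)(a,b)+a\big(d_S(\sharp b)\big)-b\big(d_S(\sharp a)\big)\\
&=-d_S\big(\pi(a,b)\big).
\end{align*}
If the ends are independent of $\varepsilon$, then $\partial_\varepsilon\Lambda^c$ is therefore exact, and $\Omega^c$ is independent of $\varepsilon$. Call a chart of $H$ a \emph{box} if its image is a product $U\times N$, with $N$ a domain, on which $\bs$ is the first projection. By linear interpolation, the claim holds for families within one box.

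Now take any two families with the same ends. Their paths at $o$ are homotopic in the source fiber. Subdivide the homotopy square such that each cell is mapped into a box. The two families and their common ends prescribe germs over the boundary of the square. Extend each interior vertex to a smooth germ $(S,o)\to H$ over the common source map. For each interior edge, join the germs at its ends by a family whose path at $o$ stays in the boxes of both adjacent cells. This is possible by covering the edge with smaller boxes. The sum of the forms around each cell vanishes near $o$, and summation over all cells proves the claim.

Since the source fibers are connected, a chain of boxes shows that each point of $H$ has a neighborhood $S$ with a family $c$ from $\eins\circ\bs$ to the inclusion of $S$. By the claim, the forms $\Omega^c$ fit together to a closed 2-form $\Omega$ on $H$, and
\begin{equation}\label{eqn:ends}
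\Omega^c\ =\ c_1^*\Omega-c_0^*\Omega
\end{equation}
for every family. If $c$ leads from the units to $g$, then the right translate $ck$ leads from $k$ to $gk$ and has the same $a$ and $\gamma$. Hence $\Omega$ is multiplicative.

To verify (\ref{eqn:moment}), choose a smooth map $g(r,\varepsilon)$ of two real variables such that $\bs\circ g$ is independent of $\varepsilon$, with $\partial_\varepsilon g=X$ and $\partial_rg=Y$ at the origin. Put $b:=\theta^H(\partial_\varepsilon g)$ and $c(r,\varepsilon,t):=g(r,\varepsilon t)$. Because of $b(\sharp b)=0$, we have $\Lambda^c(\partial_\varepsilon)=0$, whereas
$$\Lambda^c(\partial_r)\ =\ \int_0^\varepsilon b\big(\partial_r(\bt\circ g)\big)(r,t)\,dt.$$
Thus $\Omega^c(\partial_\varepsilon,\partial_r)=b(\partial_r(\bt\circ g))$. As $c_0$ is independent of $\varepsilon$, (\ref{eqn:ends}) yields (\ref{eqn:moment}).

By multiplicativity, the inversion $I$ satisfies $I^*\Omega=-\Omega$. Hence (\ref{eqn:moment}) also gives
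\begin{equation}\label{eqn:moment2}
\Omega(X,Y)\ =\ -\theta^H(TI(X))\big(T\bs(Y)\big)\qquad\text{for $X\in\ker(T\bt)$.}
\end{equation}
Consider $\Omega^\flat\colon T_gH\to T_g^*H$ at an arrow $g$ with source $x$. By (\ref{eqn:moment}), it maps $\ker(T_g\bs)$ isomorphically onto the annihilator of $\ker(T_g\bt)$. By (\ref{eqn:moment2}), the induced map of quotients
$$T_xM\ \cong\ T_gH/\ker(T_g\bs)\ \longrightarrow\ \ker(T_g\bt)^*\ \cong\ (T_x^*M)^*$$
is the canonical embedding into the bidual. Therefore $\Omega^\flat$ is always injective, and it is bijective if $T_xM$ is reflexive.
\end{proof}

\begin{thebibliography}{BGJP19}

\bibitem[AB92]{AB92} M.~E.-S. A.-F. Aof and R.~Brown, \emph{The holonomy groupoid of a locally topological groupoid}, Topology Appl. \textbf{47} (1992), 97--113.

\bibitem[AM85]{AM85} R.~Almeida and P.~Molino, \emph{Suites d'Atiyah et feuilletages transversalement complets}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{300} (1985), 13--15.

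\bibitem[BGJP19]{BGJP19} D.~Belti\c{t}\u{a}, T.~Goli\'nski, G.~Jakimowicz, and F.~Pelletier, \emph{Banach--Lie groupoids and generalized inversion}, J. Funct. Anal. \textbf{276} (2019), 1528--1574.

\bibitem[CaF01]{CaF01} A.~S. Cattaneo and G.~Felder, \emph{Poisson sigma models and symplectic groupoids}, Quantization of Singular Symplectic Quotients, Progr. Math. \textbf{198}, Birkh\"auser, 2001, pp.~61--93.

\bibitem[CF03]{CF03} M.~Crainic and R.~L. Fernandes, \emph{Integrability of Lie brackets}, Ann. of Math. (2) \textbf{157} (2003), 575--620.

\bibitem[CF04]{CF04} M.~Crainic and R.~L. Fernandes, \emph{Integrability of Poisson brackets}, J. Differential Geom. \textbf{66} (2004), 71--137.

\bibitem[CMS20]{CMS20} A.~Cabrera, I.~M\u{a}rcu\c{t}, and M.~A. Salazar, \emph{On local integration of Lie brackets}, J. Reine Angew. Math. \textbf{760} (2020), 267--293.

\bibitem[Cra04]{Cra04} M.~Crainic, \emph{Prequantization and Lie brackets}, J. Symplectic Geom. \textbf{2} (2004), 579--602.

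\bibitem[Daz97]{Daz97} P.~Dazord, \emph{Groupo\"{\i}de d'holonomie et g\'eom\'etrie globale}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{324} (1997), 77--80.

\bibitem[Deb01]{Deb01} C.~Debord, \emph{Holonomy groupoids of singular foliations}, J. Differential Geom. \textbf{58} (2001), 467--500.

\bibitem[DL66]{DL66} A.~Douady and M.~Lazard, \emph{Espaces fibr\'es en alg\`ebres de Lie et en groupes}, Invent. Math. \textbf{1} (1966), 133--151.

\bibitem[EK64]{EK64} W.~T. van Est and Th.~J. Korthagen, \emph{Non-enlargible Lie algebras}, Indag. Math. \textbf{26} (1964), 15--31.

\bibitem[GN03]{GN03} H.~Gl\"ockner and K.-H. Neeb, \emph{Banach--Lie quotients, enlargibility, and universal complexifications}, J. Reine Angew. Math. \textbf{560} (2003), 1--28.

\bibitem[Klo10]{Klo10} M.~Klotz, \emph{An integrability criterion for Banach--Lie triple systems}, arXiv preprint, October 2010.

\bibitem[Kui65]{Kui65} N.~H. Kuiper, \emph{The homotopy type of the unitary group of Hilbert space}, Topology \textbf{3} (1965), 19--30.

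\bibitem[MM02]{MM02} I.~Moerdijk and J.~Mr\v{c}un, \emph{On integrability of infinitesimal actions}, Amer. J. Math. \textbf{124} (2002), 567--593.

\bibitem[MX00]{MX00} K.~C.~H. Mackenzie and P.~Xu, \emph{Integration of Lie bialgebroids}, Topology \textbf{39} (2000), 445--467.

\bibitem[Nee02]{Nee02} K.-H. Neeb, \emph{Central extensions of infinite-dimensional Lie groups}, Ann. Inst. Fourier \textbf{52} (2002), 1365--1442.

\bibitem[OR03]{OR03} A.~Odzijewicz and T.~S. Ratiu, \emph{Banach Lie--Poisson spaces and reduction}, Comm. Math. Phys. \textbf{243} (2003), 1--54.

\bibitem[Pra66]{Pra66} J.~Pradines, \emph{Th\'eorie de Lie pour les groupo\"{\i}des diff\'erentiables. Relations entre propri\'et\'es locales et globales}, C. R. Acad. Sci. Paris S\'er. A \textbf{263} (1966), 907--910.

\bibitem[PS26]{PS26} F.~Pelletier and A.~Schmeding, \emph{Flows and homotopies of Banach Lie algebroids}, arXiv:2608.28148, 2026.

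\bibitem[Sha26]{Sha26} A.~G. Shaltut, \emph{Local integration of Banach--Lie algebroids}, arXiv:2612.04748, 2026.

\bibitem[Yor69]{Yor69} J.~A. Yorke, \emph{Periods of periodic solutions and the Lipschitz constant}, Proc. Amer. Math. Soc. \textbf{22} (1969), 509--512.

\end{thebibliography}
\end{document}
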